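\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{prob}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Tor}{Tor}
\newcommand{\m}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\bS}{\mathbb S}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\op}{\mathrm{op}}

\title{Topological Hochschild cohomology of the Morava $K$-theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
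Baker and Lazarev proved that $\THH(K(1),K(1))\simeq\widehat{KU}_2$ at the prime~$2$. We extend this calculation to all primes and heights. For every $\bS$-algebra structure on the ring spectrum $K(n)$, topological Hochschild cohomology is a free $\widehat{E(n)}$-module of rank $\prod_{i=1}^n(p^i-1)$, on generators of explicit degrees. More generally, the topological Hochschild cohomology of every $2$-periodic Morava $K$-theory is finite and free over Lubin--Tate theory. The rank attained by $K(n)$ is the largest possible when $n\le2$, but not when $n\ge8$.
\end{abstract}

\section*{Introduction}

The topological Hochschild cohomology $\THH(A,A)$ of a ring spectrum is its derived center. Baker and Lazarev \cite[Theorem 3.1]{BL} computed it for $K(1)$ at the prime $2$, by showing that $KU/2$ is an Azumaya algebra over $\widehat{KU}_2$. Most Morava $K$-theories are not Azumaya algebras, and their centers depend on the higher homotopies of the multiplication.

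The closest earlier work is that of Angeltveit \cite{A1}. He showed that the center of a Morava $K$-theory can be computed over Lubin--Tate theory $E$, and that its homotopy has the form
\[
E_*[[q_0,\dots,q_{n-1}]]/(u_0-F_0(q),\dots,u_{n-1}-F_{n-1}(q)),
\]
where the series $F_j$ depend on the $A_\infty$ structure. He deduced that the center is $E$ for a generic multiplication, and that at height one it is always a finite extension of degree at most $p-1$. The expectation that the center of $K(n)$ is a finite extension at every height also goes back to that paper. Further finite examples at large primes, due to Basu and Schlichtkrull, are recorded in \cite{BSS}. The presentation does not by itself imply finiteness, since the $F_j$ might vanish along a common curve modulo the maximal ideal of $E_0$.

We prove that this never happens (Theorem \ref{thm:finite}), and we find the answer for $K(n)$ (Theorem \ref{thm:main}). For all $p$ and $n$, and every $\bS$-algebra structure on $K(n)$,
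\[
\THH(K(n),K(n))\simeq\bigvee_{0\le a_j\le p^{n-j}-2}\Sigma^{-2(a_0+a_1p+\dots+a_{n-1}p^{n-1})}\widehat{E(n)}.
\]
When $p=2$ and $n=1$ there is a single summand, and this is the theorem of Baker and Lazarev. As far as we know, both results are new for every $n\ge2$. They also give the topological Hochschild homology groups of $K(n)$.

It is natural to guess that the number $\prod_{i=1}^n(p^i-1)$ of summands bounds the rank for all Morava $K$-theories, as it does at height one. We prove this at height two and disprove it at heights $n\ge8$ (Theorem \ref{thm:large}). We do not determine the largest rank for $n\ge3$. The ring structure on the center of $K(n)$ depends on the $\bS$-algebra structure when $p$ is odd and $n\ge2$ (Proposition \ref{prop:many}). This last result conflicts with the uniqueness statement of \cite{A2}; nothing else in the paper depends on either of them.

Our starting point is the description of Morava $K$-theories as Thom spectra over tori, due to Hopkins and Lurie \cite[\S3]{HL}; see also \cite{BSS}. The center is then cut out by $n$ units in $E^0((\CP^\infty)^n)$. We show that these units satisfy a differential equation involving a power operation. It generalizes Strickland's relation between power operations and commutators at the prime $2$ \cite{Str}, and was suggested by Rezk's formula for the $K(1)$-local logarithm \cite{Rezk}. Along a formal curve the equation behaves like the Cartier operator, and this limits the order to which the defining equations can vanish.

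\subsection*{Notation and conventions}

Algebras are associative, and we work with $\infty$-categories of modules \cite{HA}. As in \cite{BL}, $\THH_\Lambda(A,A)=\mathrm F_{A\wedge_\Lambda A^\op}(A,A)$ denotes cohomology, and $\THH=\THH_\bS$.

Let $E$ be the Lubin--Tate spectrum of a formal group of height $n\ge1$ over a perfect field $k$ of characteristic $p$. Let $\m$ be the maximal ideal of $E_0$. We fix a $p$-typical coordinate $x\in\widetilde E^0(\CP^\infty)$, with group law $F$. Its restriction to $\CP^1$ gives a unit $u\in\pi_2E$, by which we identify $\pi_{2j}E$ with $E_0$. Let $u_j$ be the coefficient of $x^{p^j}$ in $[p](x)$. Then $u_0=p,u_1,\dots,u_{n-1}$ is a regular system of parameters and $u_n$ is a unit. For a $p$-typical law the invariant differential is $dx$ modulo $(p,u_1)$; this follows from the recursion for the logarithm \cite[A2.2]{Rav}.

A \emph{Morava $K$-theory over $E$} is an $E$-algebra $K$ whose unit induces $E_*/\m\cong\pi_*K$.

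We write $R=\widehat{E(n)}$ for the $K(n)$-localized Johnson--Wilson spectrum, $v_j\in R_*$ for the coefficient of $x^{p^j}$ in its $p$-series, and $I=(v_0,\dots,v_{n-1})$. By $K(n)$ we mean $R/I$ with its usual homotopy multiplication (either of the two if $p=2$). For the Honda formal group over a finite field containing $\mathbb F_{p^n}$, there is a map $R\to E$ of commutative $\bS$-algebras, and $E_*$ is finite free over $R_*$ \cite[\S5.4]{Rog}. In this case we use the standard coordinate, so that $u_j=u^{1-p^j}v_j$ and, for $n\ge2$, $u_n\equiv1\bmod\m^2$.

We use two results from \cite[\S\S1, 3]{A1}. If $y\in R_*$ is not a zero divisor, then $R/y$ admits an $R$-algebra structure. If $A$ is an $R$-algebra structure on $R/(y_1,\dots,y_r)$ for a regular sequence, then
\begin{equation}\label{eq:Ang}
\pi_*\THH_R(A,A)=R_*[[q_1,\dots,q_r]]/(y_i-F_i(q)),\qquad |q_i|=-|y_i|-2,\tag{$*$}
\end{equation}
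where the $F_i$ are homogeneous and have no constant term.

\section{Twisted group algebras of tori}

In this section we describe the center in terms of units in the cohomology of $X=(\CP^\infty)^r$. Put $\cO=E^0(X)=E_0[[x_1,\dots,x_r]]$.

The $2$-cell of the $i$th factor defines $\sigma_i\in\pi_2\Sigma^\infty_+X$. As $\Sigma^\infty_+X$ is a commutative ring spectrum, multiplication by the $\sigma_i$ gives commuting operators
\[
D_i\colon N^*(X)\longrightarrow N^{*-2}(X)
\]
for every spectrum $N$. Explicitly, one pulls back along $S^2\times X\to X$ and takes the component on the top cell of $S^2$. For $N=E$ this is the invariant derivation, given by $g(\dots,x_i+_F\epsilon,\dots)=g+\epsilon D_ig$ with $\epsilon^2=0$.

For $N=gl_1E$ we have $N^0(X)=\cO^\times$ and $N^{-2j}(X)=\cO$ for $j>0$. The identities
\[
f+\epsilon Df=f\cdot(1+\epsilon Df/f),\qquad 1+\epsilon'(g+\epsilon Dg)=(1+\epsilon'g)(1+\epsilon\epsilon'Dg)
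\]
show that the operator is $f\mapsto D_if/f$ on $N^0(X)$, and is the derivation $D_i$ on $N^{-2j}(X)$.

\begin{defi}
A \emph{twisting} of rank $r$ is a pointed map $\tau\colon X\to B^2GL_1E$. It determines a class in $(gl_1E)^2(X)$, and hence units $f_i=D_i\tau\in\cO^\times$. We call $\tau$ \emph{regular} if the elements $f_i(0)-1$ are part of a regular system of parameters of $E_0$. We put
\[
Z(\tau)=\cO/(f_1-1,\dots,f_r-1),\qquad Z(\tau)/\m=k[[x_1,\dots,x_r]]/J(\tau),\qquad\mu(\tau)=\dim_kZ(\tau)/\m .
\]
\end{defi}

Let $A(\tau)$ be the Thom $E$-algebra of the loop map $\Omega\tau\colon(S^1)^r\to BGL_1E$. As a module it is the smash product of the $E/(f_i(0)-1)$. For the external sum of two twistings, $A$ is the smash product, $Z$ is the completed tensor product, and $\mu$ is the product.

If $\tau$ is regular, the $f_i-1$ together with the $x_i$ are part of a regular system of parameters of $\cO$. So the $f_i-1$ form a regular sequence, and $Z(\tau)$ is regular local of dimension $n$.

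Part (a) below follows \cite{HL} and the universal property of \cite{AB}.

\begin{prop}\label{prop:thom}
{\rm(a)} Let $y_1,\dots,y_r$ be part of a regular system of parameters of $E_0$, and let $A$ be an $E$-algebra whose unit induces $E_*/(y)\cong\pi_*A$. Then $A\simeq A(\tau)$ for a twisting with $f_i(0)=1+y_i$.

{\rm(b)} If $\tau$ is regular, then $\pi_*\THH_E(A(\tau),A(\tau))\cong Z(\tau)[u^{\pm1}]$ as $E_*$-algebras.
\end{prop}

\begin{proof}
Regard $\tau$ as a local system of presentable $E$-linear categories $\tau_x$, each equivalent to $\mathrm{Mod}_E$. Its colimit $\mathcal C$ is also its limit. Evaluation at the base point is conservative and preserves colimits, and its left adjoint sends $E$ to a compact generator. The endomorphism algebra of this generator is the colimit of $\Omega\tau$. Thus $\mathcal C$ is the category of $A(\tau)$-modules.

(a) Let $Y$ be the space of pairs consisting of a point of $B^2GL_1E$ and an $E$-linear functor from the corresponding category to $\mathrm{Mod}_A$ which is equivalent to the free module functor. There is a fibre sequence
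\[
BGL_1E\longrightarrow BGL_1A\longrightarrow Y\longrightarrow B^2GL_1E .
\]
The first map is surjective on homotopy groups. Hence $\pi_2Y=1+(y)$, and the odd homotopy groups of $Y$ vanish. The elements $1+y_i$ define a map from the $2$-skeleton of $X$ to $Y$, and it extends over $X$ because all cells are even. We obtain a twisting $\tau$ and a functor $\mathcal C\to\mathrm{Mod}_A$ taking the generator to $A$. The resulting algebra map $A(\tau)\to A$ is an isomorphism on homotopy, as both sides are the same quotient of $E_*$.

(b) The center is the endomorphism algebra of the identity in
\[
\Fun_E(\mathcal C,\mathcal C)=\lim_{(x,y)\in X\times X}\Fun_E(\tau_x,\tau_y).
\]
The component of the identity at $(x,y)$ is the colimit of parallel transport over all paths from $x$ to $y$. In other words, the identity is $\Delta_!E$, where $\Delta$ is the diagonal and $E$ is the unit local system on $X$. So the center is the spectrum of sections of $\Delta^*\Delta_!E$ over $X$, and $\Delta_!$ gives an $E$-algebra map from $\mathrm F(X_+,E)$ to the center.

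By base change, $\Delta^*\Delta_!E$ is the colimit, along the projection $LX\simeq(S^1)^r\times X\to X$, of the holonomy of $\tau$. This rank one local system is trivial on the constant loops, and its monodromy around the $i$th circle is $f_i^{\pm1}$ by the definition of $D_i$. The cells of the torus give a finite spectral sequence whose second page is the Koszul homology of the $f_i-1$ on $\cO[u^{\pm1}]$. It is concentrated on the bottom cell, and the claim follows.
\end{proof}

The comparison of ground rings is due to Angeltveit \cite[\S6]{A1}. We include a proof of the form we need.

\begin{lem}\label{lem:ground}
Let $\Lambda$ be $R$, or $E$ with $k$ algebraic over $\Fp$. Let $K$ be an $\bS$-algebra whose homotopy multiplication comes from a $\Lambda$-ring spectrum with $K_*$ the graded residue field of $\Lambda_*$. Then $K$ is equivalent as an $\bS$-algebra to a $\Lambda$-algebra with the same homotopy $\Lambda_*$-algebra, and $\THH_\Lambda(K,K)\simeq\THH(K,K)$.
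\end{lem}

\begin{proof}
The ring $\Lambda_*K=\Lambda_*\Lambda\otimes_{\Lambda_*}K_*$ is commutative. It is a filtered colimit of \'etale $K_*$-algebras, by the structure of the Morava stabilizer algebra \cite[\S6.1]{Rav}. The action map $\Lambda_*K\to K_*$ is therefore the localization at a set of idempotents. Invert these in the $\Lambda$-algebra $\Lambda\wedge K$ \cite[\S7.2.3]{HA}. The result is a $\Lambda$-algebra, and the $\bS$-algebra map from $K$ to it is an equivalence.

The maximal ideal of $\Lambda_*$ is generated by a sequence which is regular on both $\Lambda_*$ and $\Lambda_*\Lambda$. Hence
\[
\Tor^{\Lambda_*\Lambda}(\Lambda_*,K_*)=\Tor^{\Lambda_*K}(K_*,K_*)=K_*,
\]
and so $\Lambda\wedge_{\Lambda\wedge\Lambda}K\simeq K$. Extension of scalars along $K\wedge K^\op\to K\wedge_\Lambda K^\op$ now gives the second assertion.
\end{proof}

\section{Twistings and a power operation}

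In this section we find the equations satisfied by the units $f_i$.

Write $[p](t)=t\cdot\langle p\rangle(z)$, where $z=t^{p-1}$ and $\langle p\rangle(z)=p+u_1z+\cdots$. Restriction to $BC_p$ identifies $E^0(X\times B\Sigma_p)$ with $\cO[[z]]/(z\langle p\rangle(z))$, and $\langle p\rangle(z)$ is the transfer of $1$ to $BC_p$. The total power operation has the form
\[
P(g)=g^p+\theta(g)z+O(z^2),\qquad\theta\colon\cO\longrightarrow\cO/p .
\]
The operation $\theta$ is natural in $X$. Put $C(g,g')=((g+g')^p-g^p-g'^p)/p$. The product and sum formulas for $P$ \cite{BMMS} give
\begin{equation}\label{eq:theta}
\theta(gg')=g^p\theta(g')+g'^p\theta(g),\qquad\theta(g+g')=\theta(g)+\theta(g')+u_1C(g,g').
\end{equation}
In particular $\theta(p)=-u_1$, and $\theta$ is continuous. Let $\chi\in E_0/p$ be defined by $\theta(x)=\chi x+O(x^2)$.

Statements like the next one appear in \cite{Str,Hahn}.

\begin{lem}\label{lem:shift}
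The element $\theta(u_{n-1})$ is a unit. If $n\ge2$, then $\chi\equiv-1\bmod\m$ and
\[
\theta(u_j)\equiv\chi u_{j+1}\mod(p)+\m^2\qquad(0\le j\le n-1).
\]
\end{lem}

\begin{proof}
For $n=1$ use $\theta(p)=-u_1$. Let $n\ge2$, write $[p](x)=\sum a_ix^i$, and work modulo $(p,\m^2,x^{p^n+1})$. By naturality, $\theta([p](x))$ is obtained by substituting $[p](x)$ for $x$ in $\theta(x)$. Since $a_i\in\m$ for $i<p^n$, we have $[p](x)^2\equiv0$, so $\theta([p](x))\equiv\chi\cdot[p](x)$. On the other hand, \eqref{eq:theta} and $u_1\in\m$ give $\theta([p](x))\equiv\sum_{i<p^n}\theta(a_i)x^{pi}$. Compare the coefficients of $x^{p^{j+1}}$. The case $j=0$ shows that $\chi\equiv-1\bmod\m$.
\end{proof}

\begin{prop}\label{prop:eq}
There is a constant $\kappa\in\Fp^\times$, depending only on $p$, such that for every twisting the elements $g_{ij}=D_jf_i/f_i$ satisfy
\begin{enumerate}
\item[\rm(a)] $g_{ij}=g_{ji}$ in $\cO$;
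\item[\rm(b)] $\theta(f_i)=\kappa f_i^p\,D_i^{p-2}g_{ii}$ in $\cO/p$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $g_{ij}=D_jD_i\tau$, which proves (a). Similarly $D_i^{p-2}g_{ii}=D_i^p\tau$.

For (b), localize at $p$ and put $G=\mathrm F(X_+,gl_1E)$. Then $f_i\in\pi_0G$, $\pi_{2p-3}G=0$ and $\pi_{2p-2}G=\cO$. Let $\alpha_1\in\pi_{2p-3}\bS$ be the generator, so $\alpha_1=\eta$ if $p=2$. The Toda bracket $\langle f_i,\alpha_1,p\rangle$ is a well defined element of $\cO/p$. Indeed $\pi_{2p-2}\bS$ is zero for odd $p$, and for $p=2$ it is generated by $\eta^2$, while $f_i\circ\eta=0$. We compute the bracket twice, up to units depending only on $p$.

First, $\tau$ and the action of the $i$th copy of $\CP^\infty$ on $X$ give a map $\Sigma^\infty\CP^\infty\to\Sigma^2G$. It is $f_i$ on the bottom cell, and its composite with $\sigma_i^p$ is $D_i^p\tau$. The class $\sigma_i^p$ factors through $\Sigma^\infty\CP^p$ and has degree $p!$ on the top cell. There is a $p$-local splitting
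\[
\Sigma^\infty\CP^p\simeq(S^2\cup_{\alpha_1}e^{2p})\vee S^4\vee\dots\vee S^{2p-2}.
\]
The components of $\sigma_i^p$ on the wedge of spheres lie in positive even stems below $2p-2$, and so vanish. Therefore $D_i^p\tau$ represents $\langle f_i,\alpha_1,p!\rangle$.

Second, the infinite loop structure of $GL_1E$ is the multiplicative one. Hence the unit $P(f_i)/f_i^p$ is the composite of the reduced transfer $\Sigma^\infty B\Sigma_p\to\bS$ with $f_i\colon\bS\to G$. The $p$-local $(2p-2)$-skeleton of $\Sigma^\infty B\Sigma_p$ is $S^{2p-3}\cup_pe^{2p-2}$, and the transfer is a unit multiple of $\alpha_1$ on the bottom cell \cite{KP}. So the restriction of $P(f_i)/f_i^p$ to this skeleton represents the bracket.

This restriction is the primary obstruction, in $H^{2p-2}(B\Sigma_p;\cO)=\cO/p$, to a null homotopy of the pointed map from $B\Sigma_p$ to the identity component of $\mathrm{Map}(X,GL_1E)$. The obstruction depends only on the underlying space of the target, so it can also be computed additively, from
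\[
P(f_i)/f_i^p-1=\theta(f_i)f_i^{-p}z+O(z^2).
\]
The leading term of $z$ generates $H^{2p-2}(B\Sigma_p;\mathbb Z_{(p)})$. Thus the obstruction is $\theta(f_i)/f_i^p$, up to a unit depending only on $p$.
\end{proof}

\begin{cor}\label{cor:first}
If $f_1(0)=1+u_{n-1}$, then $f_1(x_1,0,\dots,0)-1$ has order at most $p-1$ modulo $\m$.
\end{cor}

\begin{proof}
By \eqref{eq:theta} and Lemma \ref{lem:shift}, $\theta(f_1(0))$ is a unit. Hence so is $(D_1^{p-2}g_{11})(0)$. This element would vanish modulo $\m$ if the order were at least $p$.
\end{proof}

\section{Finiteness of the center}

In this section we bound the order of vanishing of the equations $f_i=1$ along curves. Until Theorem \ref{thm:finite} we assume that $n\ge2$ and that $\tau$ is a regular twisting of rank $n$. Put $Z=Z(\tau)$. The $x_i$ form a basis of the cotangent space $\m_Z/\m_Z^2$.

An \emph{arc} is a local homomorphism $Z\to V$, inducing an isomorphism of residue fields, to a complete discrete valuation ring. Let $v$ be the valuation and $s$ a uniformizer. Put $B=E_0[[s]]$ and $\partial=d/ds$. The map $B\to V$ is surjective, so the arc lifts to an $E_0$-algebra map $\gamma\colon\cO\to B$ with $\gamma(x_i)\in sB$. Define $b_i,c_i\in B$ by
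\[
b_i=\gamma(f_i)-1,\qquad\partial\gamma(g)=\sum_ic_i\,\gamma(D_ig).
\]
A bar denotes reduction modulo $\m$. Since the invariant differential is $dx$ modulo $\m$, we have $\bar c_i=\partial\overline{\gamma(x_i)}$. In particular $\partial^{p-1}c_i\in\m B$.

Fix a real number $M>0$, put $M_j=p^{j-n}M$, and suppose that
\begin{equation}\label{eq:hyp}
v(u_j)>M-M_j\qquad(0\le j\le n-1).
\end{equation}
Choose $\phi_j\in B$, of $s$-adic order greater than $M-M_j$, with the same image in $V$ as $u_j$. The elements $u_j-\phi_j$ generate the kernel of $B\to V$, because the quotient by them has maximal ideal $(s)$ and surjects onto $V$. We may therefore write
\[
b_i=\sum_{j=0}^{n-1}b_{ij}(u_j-\phi_j),\qquad\text{and we put}\qquad h_j=\sum_i\bar c_i\bar b_{ij}\in k[[s]].
\]
Setting $s=0$ shows that $(\bar b_{ij}(0))$ is the matrix expressing the $f_i(0)-1$ in the basis $u_j$ of $\m/\m^2$. It is invertible and independent of the arc. For $g\in k[[s]]$ write $\nu(g)=\ord(g)+1$.

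\begin{prop}\label{prop:arc}
Under hypothesis \eqref{eq:hyp}, $\nu(h_j)>M_j$ for $0\le j\le n-1$.
\end{prop}

\begin{proof}
\emph{Step 1: a chain rule.} Put $w_i=\partial b_i/(1+b_i)=\sum_jc_j\gamma(g_{ij})$. Adjoin variables $y_0,\dots,y_n$ to $\cO/p$, and extend the derivations by $D_jy_0=y_j$ and $D_jy_i=g_{ij}$ for $i\geq1$. By Proposition \ref{prop:eq}(a) they still commute. On $B\otimes_{E_0}(\cO/p)[y]$ the operators $\sum_i\partial^a(c_i)D_i$, for $a\ge0$, commute with one another. Jacobson's formula for the $p$th power of a sum then gives
\[
\Bigl(\partial+\sum c_iD_i\Bigr)^p=\partial^p+\sum c_i^pD_i^p+\sum\partial^{p-1}(c_i)D_i .
\]
Apply this to $y_0$, and then apply $\gamma$. Under $\gamma$ the operator $\partial+\sum c_iD_i$ becomes the extension of $\partial$ with $y_0\mapsto\sum c_iy_i$ and $y_i\mapsto w_i$. Expanding $\partial^{p-1}(\sum c_iy_i)$ by the Leibniz rule, and using Proposition \ref{prop:eq}(b), we obtain
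\begin{equation}\label{eq:chain}
\kappa\sum_i\sum_{a=1}^{p-1}\binom{p-1}{a}\partial^{p-1-a}(c_i)\,\partial^{a-1}(w_i)=\sum_ic_i^p\,\frac{\gamma(\theta f_i)}{(1+b_i)^p}\qquad\text{in }B/p .
\end{equation}

\emph{Step 2: discarding small terms.} We work in
\[
B/(p,\m^2)=k[[s]]\oplus\bigoplus_{j=1}^{n-1}u_jk[[s]].
\]
Call an element \emph{negligible} if its first component has order greater than $M-p$ and its other components have order greater than $M/p-p$. These elements form an ideal, and $\equiv$ will denote congruence modulo this ideal.

Let $\beta$ be the least integer greater than $M-M_{n-1}=(p-1)M/p$. Then $b_i\in\mathfrak a=\m B+s^\beta B$, and $2\beta>M$. It follows that these elements are negligible:
\begin{itemize}
\item the products $\partial^a(b_i)\partial^{a'}(b_i)$ with $a+a'\le p-1$;
\item the elements of $\m\mathfrak a$, and their derivatives of order at most $p-1$;
\item the multiples of $s^{p(\beta-1)}$, and hence $b_i^p$ and $w_i^p$.
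\end{itemize}
Put $h=\sum c_ib_i$. Since $w_i=\partial b_i-b_i\partial b_i/(1+b_i)$, the first item allows us to replace $w_i$ by $\partial b_i$ in \eqref{eq:chain}. The missing term of the Leibniz expansion of $\partial^{p-1}h$ is $\sum\partial^{p-1}(c_i)b_i$, which lies in $\m\mathfrak a$. So the left side of \eqref{eq:chain} is congruent to $\kappa\,\partial^{p-1}h$.

For the right side, identify $B$ with $E^0(\CP^\infty)$, so that $\theta$ is defined on $B$. By \eqref{eq:theta}, the difference $\delta=\gamma\theta-\theta\gamma\colon\cO\to B/p$ is additive and satisfies
\[
\delta(gg')=\gamma(g)^p\delta(g')+\gamma(g')^p\delta(g).
\]
It is continuous and vanishes on $E_0$. Hence $\delta(g)=\sum_j\lambda_j\gamma(D_jg)^p$ for some $\lambda_j\in B/p$. By the symmetry of $g_{ij}$,
\[
\sum_ic_i^p\delta(f_i)\equiv\sum_j\lambda_j\Bigl(\sum_ic_i\gamma(g_{ij})\Bigr)^p=\sum_j\lambda_jw_j^p\equiv0 .
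\]
So we may replace $\gamma(\theta f_i)$ by $\theta(1+b_i)$. Now $b_i$ is the sum of $\sum_jb_{ij}u_j$ and a multiple of $s^\beta$. Expand $\theta(1+b_i)$ by \eqref{eq:theta}. The terms involving $C$ lie in $u_1\mathfrak a\subset\m\mathfrak a$, the terms $u_j^p\theta(b_{ij})$ lie in $\m^2B$, and $\theta$ carries multiples of $s^\beta$ to multiples of $s^{p(\beta-1)}$. Thus $\theta(1+b_i)\equiv\sum_j\theta(u_j)b_{ij}^p$, and we have shown that
\begin{equation}\label{eq:cartier}
\kappa\,\partial^{p-1}h\equiv\sum_{j=0}^{n-1}\theta(u_j)h_j^p .
\end{equation}

\emph{Step 3: descending induction.} The first component of $h$ is $h_n:=-\sum_jh_j\bar\phi_j$. Its $u_j$-component is $h_j+O(s^\beta)$. For any $g\in k[[s]]$ we have
\[
\ord(\partial^{p-1}g)+p\ge\nu(g),\qquad\ord(g^p)+p=p\,\nu(g).
\]
Suppose that $\lambda=\min_{j<n}\nu(h_j)/M_j$ is at most $1$. Then
\[
\nu(h_n)>\min_j(\lambda M_j+M-M_j)\ge\lambda M .
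\]
By Lemma \ref{lem:shift}, the first component of the right side of \eqref{eq:cartier} is a unit times $h_{n-1}^p$. Hence $p\,\nu(h_{n-1})>\lambda M$, that is, $\nu(h_{n-1})>\lambda M_{n-1}$.

For $0\le j\le n-2$, the $u_{j+1}$-component of the right side is $-h_j^p$ plus a constant multiple of $h_{n-1}^p$. So either $p\,\nu(h_j)>M/p\ge\lambda M_{j+1}$, or
\[
p\,\nu(h_j)\ge\min\bigl(\nu(h_{j+1}),\,p\,\nu(h_{n-1})\bigr).
\]
By descending induction $\nu(h_j)>\lambda M_j$ for every $j$. This contradicts the definition of $\lambda$.
\end{proof}

We need two consequences. The \emph{tangent vector} of an arc is the induced linear map $\m_Z/\m_Z^2\to sV/s^2V\cong k$.

\begin{cor}\label{cor:tangent}
Let $0\le l\le n-1$. The tangent vectors of all arcs with $v(u_j)>(p^n-p^j)/p^l$ for $0\le j\le n-1$ lie in a single subspace of dimension $l$.
\end{cor}

\begin{proof}
Take $M=p^{n-l}$. For $j\ge l$ we have $M_j\ge1$, so $h_j(0)=0$. But $h_j(0)$ is the value of the tangent vector on $\sum_i\bar b_{ij}(0)x_i$. These $n-l$ cotangent vectors are linearly independent and do not depend on the arc.
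\end{proof}

\begin{cor}\label{cor:order}
Let $\bar\gamma\colon k[[x_1,\dots,x_n]]\to k[[s]]$ be a local $k$-algebra map with $e=\min_i\ord\bar\gamma(x_i)<\infty$. Let $p^t$ be the largest power of $p$ dividing $e$, and let $N$ be the order of the ideal $\bar\gamma(J(\tau))$. Then
\[
N\le(p^n-1)^{t+1}e\le p^ne^{n+1}.
\]
\end{cor}

\begin{proof}
Put $d=\min_i\nu(\partial\bar\gamma(x_i))$. We first show that $N\le(p^n-1)d$; we may assume that $d$ is finite. Lift $\bar\gamma$ to $\gamma\colon\cO\to B$ with $\gamma(x_i)\in sB$. The $b_i$ and $s$ form a regular system of parameters of $B$, so $V=B/(b_1,\dots,b_n)$ defines an arc. As $V/\m V=k[[s]]/(s^N)$, we have $v(u_j)\ge N$ for all $j$.

If $N>(p^n-1)d$, then \eqref{eq:hyp} holds with $M=p^nd$, and so $\nu(h_j)>d$ for all $j$. This is impossible, since the $h_j$ are obtained from the $\bar c_i$ by an invertible matrix.

Now use induction on $t$. If $d\le(p^n-1)^te$ we are done, and this covers $t=0$, where $d=e$. Otherwise $d>e$, and all terms of the $\bar\gamma(x_i)$ of degree less than $d$ have exponents divisible by $p$. Thus $\bar\gamma(s)\equiv\gamma'(s^p)\bmod s^d$ for a map $\gamma'$ with minimal order $e/p$. By induction, $J(\tau)$ has order at most $(p^n-1)^te<d$ along $\gamma'(s^p)$. It therefore has the same order along $\bar\gamma$.
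\end{proof}

\begin{theorem}\label{thm:finite}
Let $K$ be any Morava $K$-theory over $E$, at any prime and any height $n\geq1$. Then $\THH_E(K,K)$ is a finite free $E$-module. Its homotopy is even, and its $\pi_0$ is a regular local ring. Its rank $\mu$ satisfies
\[
\mu\le p-1\quad(n=1),\qquad\mu\le(p-1)(p^2-1)\quad(n=2),\qquad\mu<p^{(n+1)^n}\quad(\text{all }n).
\]
If $k$ is algebraic over $\Fp$, the same holds for $\THH(K,K)$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:thom} we may take $K=A(\tau)$ with $f_1(0)=1+u_{n-1}$. If $\mu(\tau)$ is finite, then $Z(\tau)$ is finite over $E_0$ by completeness. It is then free of rank $\mu(\tau)$ by the Auslander--Buchsbaum formula, since both rings are regular of dimension $n$. So it is enough to bound $\mu(\tau)$. This number is unchanged when $\tau$ is pushed forward to the Lubin--Tate spectrum over $\bar k$, so we assume that $k$ is algebraically closed.

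We construct $g_1,\dots,g_n\in J(\tau)$ such that the lengths
\[
\mu_i=\dim_kk[[x_1,\dots,x_n]]/(g_1,\dots,g_i,x_{i+1},\dots,x_n)
\]
are finite. Take $g_1=f_1-1$. Then $\mu_1\le p-1$ by Corollary \ref{cor:first}, which settles $n=1$.

Suppose that $g_1,\dots,g_{i-1}$ have been found. The quotient by $g_1,\dots,g_{i-1},x_{i+1},\dots,x_n$ is a one-dimensional complete intersection. Index its minimal primes by $b$, and let $m_b$ be their multiplicities. The normalization of each branch is a power series ring over $k$. The colength of an element $g$ is $\sum_bm_b\ord_bg$.

Let $e_b$ and $N_b$ be the invariants of Corollary \ref{cor:order} for the branch $b$. Taking $g=x_i$ gives $\sum m_be_b\le\mu_{i-1}$. Choose for $g_i$ a linear combination of the $f_j-1$ which has order $N_b$ on every branch. Then
\[
\mu_i=\sum_bm_bN_b\le p^n\sum_bm_be_b^{n+1}\le p^n\mu_{i-1}^{n+1}.
\]
By induction $\mu_i\le p^{(n+1)^i-1}$, and $\mu(\tau)\le\mu_n$.

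If $n=2$, each $e_b\le\mu_1<p$ is prime to $p$. So $N_b\le(p^2-1)e_b$, and $\mu_2\le(p^2-1)(p-1)$. The last assertion follows from Lemma \ref{lem:ground}.
\end{proof}

\section{Topological Hochschild cohomology of $K(n)$}

We now come to the main calculation. The grading of $K(n)$ gives a lower bound for the rank, and Corollary \ref{cor:tangent} shows that it is attained.

\begin{theorem}\label{thm:main}
Let $p$ be any prime and $n\ge1$. For every $\bS$-algebra structure on the ring spectrum $K(n)$, the center is a free $\widehat{E(n)}$-module of rank $\prod_{i=1}^n(p^i-1)$. More precisely,
\[
\THH(K(n),K(n))\simeq\bigvee_{0\le a_j\le p^{n-j}-2}\Sigma^{-2(a_0+a_1p+\dots+a_{n-1}p^{n-1})}\widehat{E(n)}.
\]
\end{theorem}

\begin{proof}
By Lemma \ref{lem:ground} we may regard $K(n)$ as an $R$-algebra and work over $R$. Put $Z_*=\pi_*\THH_R(K(n),K(n))$. By \eqref{eq:Ang} this is a complete graded regular local ring, with residue field $K(n)_*$ and parameters $q_0,\dots,q_{n-1}$ of degrees $-2p^i$. Give $q_i$ weight $p^i$.

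The element $v_j\in Z_*$ is a convergent sum of integer multiples of monomials $v_n^mq^A$ of degree $2p^j-2$ and positive weight. Such a monomial has weight $m(p^n-1)-(p^j-1)$. Hence $m\ge1$, and the weight is at least $p^n-p^j$. Let $U_j\in\Fp[q_0,\dots,q_{n-1}]$ be the coefficient of $v_n$ in this sum, reduced modulo $p$. It is homogeneous of weight $p^n-p^j$.

We claim that the $U_j$ have no common zero $a\neq0$ over $\overline{\mathbb F}_p$. Suppose that they do. Let $l$ be least with $a_l\neq0$, and rescale so that $a_l=1$. Let $E$ be the Honda theory over a finite field $k$ containing $\mathbb F_{p^n}$ and the $a_i$. Then $K=E\wedge_RK(n)$ is a Morava $K$-theory over $E$. As $E$ is finite free over $R$,
\[
Z=\pi_0\THH_E(K,K)=(E_*\otimes_{R_*}Z_*)_0 .
\]
This ring has parameters $Q_i=u^{p^i}q_i$, and $u_j$ is congruent to a lift of $U_j(Q)$ modulo monomials of greater weight.

If $n=1$, then $U_0=0$. So $\dim_kZ/\m>p-1$, contrary to Theorem \ref{thm:finite}.

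Let $n\ge2$, and let $\mathbf e_0,\dots,\mathbf e_{n-1}$ be the basis of the tangent space dual to the $Q_i$. For $i<l$ consider the arc obtained by killing all parameters except $Q_i$. It has tangent vector $\mathbf e_i$, and
\[
v(u_j)\ge(p^n-p^j)/p^i>(p^n-p^j)/p^l\qquad\text{for all }j.
\]
Next consider the arc
\[
Z\longrightarrow Z/\bigl(Q_i\ (i<l),\ \ Q_i-[a_i]Q_l^{p^{i-l}}\ (i>l)\bigr),
\]
where $[a_i]$ is the Teichm\"uller lift. It has tangent vector $\mathbf e_l$. A monomial of weight $w$ has valuation at least $w/p^l$. Since $U_j(a)=0$ and $v(p)>0$, we again have $v(u_j)>(p^n-p^j)/p^l$ for all $j$. By Corollary \ref{cor:tangent}, the vectors $\mathbf e_0,\dots,\mathbf e_l$ lie in a subspace of dimension $l$. This contradiction proves the claim.

It follows that $U_0,\dots,U_{n-1}$ is a regular sequence. The associated graded ring of $Z_*$ for the weight filtration is $K(n)_*[q]$, and the initial form of $v_j$ is $v_nU_j$. So the associated graded ring of $Z_*/IZ_*$ is $K(n)_*\otimes\Fp[q]/(U)$. The Poincar\'e series of $\Fp[q]/(U)$ by weight is
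\[
\prod_{j=0}^{n-1}\frac{1-T^{p^n-p^j}}{1-T^{p^j}}=\prod_{j=0}^{n-1}\ \sum_{a_j=0}^{p^{n-j}-2}T^{a_jp^j}.
\]
The ring $Z_*$ is finite free over $R_*$ by Theorem \ref{thm:finite} and faithful flatness. By Nakayama's lemma, any monomial basis of $\Fp[q]/(U)$ is a basis of $Z_*$. A monomial of weight $w$ has degree $-2w$, which gives the stated splitting.
\end{proof}

\begin{example}
For $n=1$ the wedge is $\bigvee_{a=0}^{p-2}\Sigma^{-2a}\widehat{E(1)}\simeq\widehat{KU}_p$, in agreement with \cite{BL,A1}. For $p=n=2$ we obtain
\[
\THH(K(2),K(2))\simeq\widehat{E(2)}\vee\Sigma^{-2}\widehat{E(2)}\vee\Sigma^{-4}\widehat{E(2)}.
\]
\end{example}

Let $\mathcal I$ be the graded injective hull of $K(n)_*$ over $R_*$. It is a shift of $R_*/(v_0^\infty,\dots,v_{n-1}^\infty)$.

\begin{cor}
For every $\bS$-algebra structure on $K(n)$, the topological Hochschild homology groups form the $R_*$-module
\[
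\bigoplus_{0\le a_j\le p^{n-j}-2}\Sigma^{2(a_0+a_1p+\dots+a_{n-1}p^{n-1})}\mathcal I .
\]
\end{cor}

\begin{proof}
By \cite[\S\S1, 6]{A1}, homology may also be computed over $R$. It is a $Z_*$-module $H$ with an exhaustive increasing filtration. The associated graded is the divided power module $\Gamma_{K(n)_*}[\bar q_0,\dots,\bar q_{n-1}]$, on which $q_i$ lowers the $i$th divided power by one.

Thus $H$ is torsion for the maximal ideal $(q)$ and has socle $K(n)_*$, so it embeds in the injective hull of $K(n)_*$ over $Z_*$. The $r$th stage of the filtration is killed by $(q)^{r+1}$ and has the same length as $Z_*/(q)^{r+1}$. So $H$ is the whole injective hull, which is $\mathrm{Hom}_{R_*}(Z_*,\mathcal I)$. Now apply Theorem \ref{thm:main}.
\end{proof}

Unlike the module structure, the ring structure of the center varies.

\begin{prop}\label{prop:many}
Let $p$ be odd and $n\ge2$, and let $E$ be the Honda theory over $\mathbb F_{p^n}$. The $E_0$-algebra $(E_*\otimes_{R_*}\pi_*\THH(K(n),K(n)))_0$ is an invariant of the $\bS$-algebra structure on $K(n)$. It takes uncountably many values.
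\end{prop}

\begin{proof}
An equivalence of $\bS$-algebras induces an equivalence of centers as ring spectra. Two $R$-algebra structures thus give two maps $\psi,\psi'\colon R_*\to Z_*$, whose formal group laws are strictly isomorphic. Modulo the maximal ideal, the isomorphism is a graded strict automorphism $\sum^Ft_ix^{p^i}$ of the Honda law over $K(n)_*$. For degree reasons $t_i=0$ unless $n\mid i$, so it is multiplication by some $a\in1+p\mathbb Z_p$. By Lubin--Tate theory, $\psi$ and $\psi'$ differ by the action of $a$. This action extends to $E_*$ and is trivial on $E_0$. The first assertion follows.

Let $w=v_n^{-1}v_1^{(p^n-1)/(p-1)}\in I^2\cap R_0$, and put $y_c=p+cw$ for $c\in\mathbb Z_p^\times$. The $y_c$ generate distinct prime ideals of height one in $E_0$. Indeed, each is a regular parameter, and an ideal containing two of them has both $p$ and $u_1$ in its radical. Choose $R$-algebra structures on the factors of
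\[
K_c=R/y_c\wedge_RR/v_1\wedge_R\dots\wedge_RR/v_{n-1}.
\]
The underlying ring spectrum is $K(n)$. This is because homotopy associative products on the $R$-module $R/I$ differ by elements of the groups $\pi_{2p^i+2p^j-2}K(n)$ \cite[\S3]{A1}, which vanish for odd $p$.

By Proposition \ref{prop:thom} and Theorem \ref{thm:finite}, the invariant $Z_c$ of $K_c$ is a tensor product of finite free $E_0$-algebras, one for each factor. By \eqref{eq:Ang} the first is $E_0[[Q]]/(y_c-F(Q))$. Here $Q^{p-1}$ divides $F$, since $R_*$ lies in degrees divisible by $2p-2$. As $p-1\geq2$, the module of differentials of this factor surjects onto $E_0/y_c$. So $(y_c)$ lies in the support of $\Omega_{Z_c/E_0}$.

But $Z_c$ is a domain of characteristic zero, finite over $E_0$, so this support contains only finitely many primes of height one. Each isomorphism class therefore occurs for only finitely many $c$.
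\end{proof}

In particular, for odd $p$ and $n\ge2$ there are uncountably many inequivalent $\bS$-algebra structures on $K(n)$. This contradicts \cite[Theorem A]{A2} in that range.

\section{Centers of larger rank}

By Theorems \ref{thm:finite} and \ref{thm:main}, $E\wedge_RK(n)$ has a center of the largest possible rank when $n\le2$. In this section we show that this fails at large heights. The reason is the existence of branches of multiplicity divisible by $p$ in Corollary \ref{cor:order}.

\begin{theorem}\label{thm:large}
Let $p$ be any prime, let $n\ge8$, and let $E$ be the Honda theory over $k=\mathbb F_{p^n}$. There is a Morava $K$-theory $K$ over $E$ for which $\THH(K,K)$ has rank greater than $\prod_{i=1}^n(p^i-1)$.
\end{theorem}

We keep these hypotheses throughout the section. We first put Proposition \ref{prop:eq} in an additive form, working modulo $(p,u_1)$. There $\theta$ is additive and $D_i=\partial/\partial x_i$. Moreover, for any system of coordinates $y_i$ on $\cO$, \eqref{eq:theta} gives
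\begin{equation}\label{eq:vartheta}
\theta(g)=\vartheta_y(g)+\sum_i\theta(y_i)(\partial g/\partial y_i)^p,
\end{equation}
where $\vartheta_y$ applies $\theta$ to the coefficients of $g$ and replaces each $y_i$ by $y_i^p$.

\begin{lem}\label{lem:coord}
We have $\kappa=1$. Modulo $(p,u_1)$ we have $\chi=-1$, and there is a series $\zeta=x+O(x^2)$ in $E_0[[x]]$ with $D\zeta=1$ and $\theta(\zeta)=-\zeta$ modulo $(p,u_1)$.
\end{lem}

\begin{proof}
By naturality, $\theta(x+_Fy)$ is obtained by substituting $x+_Fy$ in $\theta(x)$. Expand by \eqref{eq:vartheta} and differentiate with respect to $y$ at $y=0$. This gives $D\theta(x)=\chi$, and hence $D\theta(g)=\chi(Dg)^p$ for all $g$.

Take a twisting of rank one with $f(0)=1+u_{n-1}$, and put $g=Df/f$. Then $g\ne0$ by the proof of Corollary \ref{cor:first}. Since $D^p=0$, we have $D^{p-1}g=-g^p$. Applying $D$ to Proposition \ref{prop:eq}(b) gives $\chi g^p=-\kappa g^p$, so $\chi=-\kappa$. Lemma \ref{lem:shift} now shows that $\kappa=1$ and $\chi=-1$.

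Fix a set-theoretic section of $E_0\to E_0/(p,u_1)$ preserving $0$ and $1$. Let $\zeta_0=x$, and let $\zeta_{m+1}$ be the coefficientwise lift of $-\theta(\zeta_m)$. Each $\zeta_m$ has $D\zeta_m=1$ modulo $(p,u_1)$. If $x^N$ divides $\zeta_m-\zeta_{m-1}$, then $x^{pN}$ divides $\zeta_{m+1}-\zeta_m$, by \eqref{eq:vartheta}. The limit is the required series.
\end{proof}

Given a twisting, write $\zeta_i=\zeta(x_i)$ and introduce the coordinates $y_i=\zeta_i/f_i$ on $\cO$. Put
\[
\omega=\sum_i(f_i-1)\,dy_i=\sum_{i,A}c_{i,A}\,y^A\frac{dy_i}{y_i},\qquad c_{i,A}\in E_0,
\]
where $A$ runs over multi-indices with $A_i\ge1$. We call $|A|$ the degree of the corresponding term.

\begin{lem}\label{lem:additive}
Modulo $(p,u_1)$, the form $\omega$ is closed and $c_{i,pA}=-\theta(c_{i,A})$.
\end{lem}

\begin{proof}
Let $\xi=\sum\zeta_j\,df_j/f_j=\sum y_j\,df_j$. The first expression is closed, by Proposition \ref{prop:eq}(a). The second differs from $-\omega$ by an exact form. So $\omega$ is closed.

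For a closed form $\xi$, the expression $\Psi_\xi(\partial)=\partial^{p-1}(\xi(\partial))-\xi(\partial^p)$ is $p$-linear in the vector field $\partial$, and it vanishes if $\xi$ is exact. This is the usual formula for the Cartier operator \cite[\S7]{Katz}. Using $D_i^{p-1}g_{ij}=-g_{ij}^p$ and Proposition \ref{prop:eq}(b), we find
\[
\Psi_\xi(D_i)=D_i^{p-1}\Bigl(\sum_j\zeta_jg_{ij}\Bigr)=-\sum_j\zeta_jg_{ij}^p-\theta(f_i)/f_i^p .
\]
Since $\theta(\zeta_j)=-\zeta_j$, it follows by $p$-linearity that for every $\partial$,
\[
\Psi_\xi(\partial)=\sum_j\frac{\theta(\zeta_j)(\partial f_j)^p-(\partial\zeta_j)^p\theta(f_j)}{f_j^p}=\sum_j\bigl(\theta(y_j)(\partial f_j)^p-(\partial y_j)^p\theta(f_j)\bigr).
\]
The second equality comes from substituting $\zeta_j=y_jf_j$.

Take $\partial=\partial/\partial y_i$. As $\partial f_j/\partial y_i=\partial f_i/\partial y_j$, the right side is $-\vartheta_y(f_i)$ by \eqref{eq:vartheta}. The left side is $-\Psi_\omega(\partial)=-\partial^{p-1}f_i$. Comparing coefficients proves the lemma.
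\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
Put $a=p^3-p^2-1$, $b=p^4-p^2-1$ and $L=(p^3-1)(p^4-1)$. In $k[[y_1,y_2]]$ define
\[
g=y_1^p+y_2^a,\qquad g'=y_2^p+y_1^b,\qquad\Phi_1=y_1^{p^4-1}+y_2^pg^p,\qquad\Phi_2=y_2^{p^3-1}+y_1^pg'^p .
\]

\emph{Step 1: the ideal $(\Phi_1,\Phi_2)$ has colength greater than $L$.} We can also write
\[
\Phi_1=y_1^{p^2}g'+y_2^{p^4-p^3},\qquad\Phi_2=y_2^{p^2}g+y_1^{p^5-p^3}.
\]
So the ideal is contained in both $(g,y_1^{p^4-1})$ and $(g',y_2^{p^3-1})$. These have colengths $a(p^4-1)$ and $b(p^3-1)$. Their sum contains $(g,g')=(y_1^p,y_2^p)$, of colength $p^2$. Hence the colength of $(\Phi_1,\Phi_2)$ is at least
\[
a(p^4-1)+b(p^3-1)-p^2=L+(p^7-p^6-p^5-p^4-p^3+p^2+1)>L .
\]

\emph{Step 2: realization by a twisting.} Write an element of $E_0$ modulo $\m^2$ as
\[
c=[c^{(n)}]+\sum_{j=0}^{n-1}[c^{(j)}]u_j,\qquad c^{(j)}\in k.
\]
For a twisting of rank two, this decomposes $\omega$ into forms $\omega^{(j)}$ over $k$. By Lemmas \ref{lem:shift}, \ref{lem:coord} and \ref{lem:additive}, and since $u_n\equiv1\bmod\m^2$, the form $\omega^{(j)}$ is closed for $j\ge2$, and
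\begin{equation}\label{eq:rec}
c_{i,pA}^{(j+1)}=\bigl(c_{i,A}^{(j)}\bigr)^p\qquad(1\le j\le n-1).
\end{equation}
Define target forms
\[
\omega_*^{(j)}=y_1^{p^{j-n+4}}\frac{dy_1}{y_1}+y_2^{p^{j-n+3}}\frac{dy_2}{y_2}\qquad(2\le j\le n-1),
\]
where a term is omitted if the exponent of $p$ in it is negative, and put $\omega_*^{(n)}=\Phi_1dy_1+\Phi_2dy_2$. These forms are closed, and they satisfy \eqref{eq:rec} for $j\ge2$.

We choose $\tau$ so that $\omega^{(j)}$ and $\omega_*^{(j)}$ agree in degrees less than $p^{j-1}$, for $2\le j\le n$. The Atiyah--Hirzebruch spectral sequence for $(gl_1E)^*(X)$ is concentrated in even degrees, so every class in it survives. We may thus start from a twisting with $f_1(0)=1+u_{n-4}$ and $f_2(0)=1+u_{n-3}$. This gives agreement in degree one.

Suppose that the required agreement holds in degrees less than $m$, where $m\geq2$. Let $j$ be such that $m<p^{j-1}$, and consider the part of $\omega^{(j)}-\omega_*^{(j)}$ of degree $m$. It has no terms with multi-index $pA$. Indeed, such a term would require $j\ge3$ and $|A|<p^{j-2}$, and it would then vanish by \eqref{eq:rec} and induction. A closed form without such terms is exact.

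Now let $H$ be any homogeneous polynomial of degree $m$ over $E_0$. We can add to $\tau$ a class with leading term $H\in H^{2m}(X;\pi_{2m-2}E)$. On leading terms $D_i$ acts as it does in ordinary cohomology, so $f_i$ is multiplied by $1+\partial H/\partial x_i+O(x^m)$. The coordinates $y_i$ change only in degrees at least $m$. Hence $\omega$ is unchanged in degrees less than $m$, and in degree $m$ it changes by
\[
d\bigl(H(f_1(0)y_1,f_2(0)y_2)\bigr).
\]
A suitable $H$ removes the discrepancies in degree $m$ for all the relevant $j$ at once. After finitely many steps we have the required $\tau$.

In particular, $J(\tau)\subset(\Phi_1,\Phi_2)+(y_1,y_2)^{p^{n-1}-1}$. By Step 1 and Nakayama's lemma, the ideal $(\Phi_1,\Phi_2)+(y_1,y_2)^{L+1}$ has colength greater than $L$. Since $L+1\le p^7-1\le p^{n-1}-1$, we conclude that $\mu(\tau)>L$.

\emph{Step 3: the remaining parameters.} For $0\le j\le n-1$ with $j\ne n-3,n-4$, choose an $R$-algebra structure on $R/v_j$. Write $E\wedge_RR/v_j=A(\tau_j)$ by Proposition \ref{prop:thom}. In \eqref{eq:Ang} the variable $q$ has degree $-2p^j$. The degree count in the proof of Theorem \ref{thm:main} shows that the series $F$ has order at least $p^{n-j}-1$ modulo $I$. Thus $\mu(\tau_j)\ge p^{n-j}-1$.

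Let $K$ be the Thom algebra of the external sum of $\tau$ and the $\tau_j$. It is a Morava $K$-theory over $E$, and its center has rank
\[
\mu(\tau)\prod_j\mu(\tau_j)>\prod_{i=1}^n(p^i-1).\qedhere
\]
\end{proof}

\section{Future directions}

Theorem \ref{thm:finite} shows that there is a largest rank at each prime and height. The general bound given there is crude.

\begin{prob}
Determine the largest rank of the center of a Morava $K$-theory of height $n\geq3$. In particular, decide whether it is $\prod_{i=1}^n(p^i-1)$ for $3\le n\le7$.
\end{prob}

The number $\prod_{i=1}^n(p^i-1)$ is the index in $GL_n(\Fp)$ of the group of upper unitriangular matrices. It is therefore also the rank over $E_0$ of the invariants of that group on the ring of Drinfeld structures of level $p$. In view of Proposition \ref{prop:many}, this suggests a way to single out some of the $\bS$-algebra structures on $K(n)$.

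\begin{prob}
Is there an $\bS$-algebra structure on $K(n)$ whose center, after extension of scalars to $E$, realizes this ring of invariants?
\end{prob}

\end{document}
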